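\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\epsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Complete Ricci flows with bounded scalar curvature]{Curvature estimates for complete four-dimensional Ricci flows with bounded scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It was recently proved that a Ricci flow on a closed $4$-manifold extends as long as its scalar curvature stays bounded. In this paper we solve the extension problem on complete $4$-manifolds, with no assumption on volume, entropy or topology. The result follows from an a priori estimate: if $|R|\le1$, then a curvature bound on a large ball at one time gives a curvature bound at its center at all earlier and later times, with constants depending only on the length of the time interval. The estimate is new also for closed manifolds. In the collapsed case it follows from a local two-sided $L^2$ curvature estimate and $\eps$-regularity. In the noncollapsed case we use the static inequality on Ricci-flat trees to show that curvature concentration can neither appear nor disappear.
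\end{abstract}

\maketitle

\section{Introduction}

The following extension theorem for the Ricci flow $\partial_tg=-2\Ric$ was proved in \cite{OA1}.

\begin{theorem}[OpenAI]\label{t:closed}
Let $g(t)$, $0\le t<T<\infty$, be a Ricci flow on a closed $4$-manifold. If the scalar curvature $R$ is uniformly bounded, then the flow extends smoothly past $T$.
\end{theorem}

This had been known for closed K\"ahler--Ricci flows \cite{Zh} and for Type I flows \cite{EMT}. Bamler--Zhang \cite{BaZh} and Simon \cite{Si1,Si2} had shown that such a flow has bounded $L^2$ curvature and converges to an orbifold. The statement is false in high dimensions \cite{OA3}.

With Ricci curvature in place of scalar curvature, the extension theorem is due to \v Se\v sum \cite{Se} for closed manifolds. Kotschwar--Munteanu--Wang \cite{KMW} gave a local quantitative version which covers complete manifolds. It is natural to ask for the same in Theorem \ref{t:closed}. The argument in \cite{OA1} concerns one closed flow. It uses the initial entropy and the Euler characteristic, and its constants depend on the flow. On a noncompact manifold the metric may collapse at infinity and the $L^2$ curvature may be infinite. The curvature may also become unbounded only along points going to infinity, so that there is no singular point to study. Thus the noncompact problem requires an estimate which is uniform over all flows.

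For complete flows, Buzano--Di Matteo \cite{BuDM} showed that the scalar curvature blows up at Type I singular points. Without volume assumptions, Ge--Jiang \cite{GeJi} proved a global backward pseudolocality theorem and a global $\eps$-regularity theorem under a scalar curvature bound, building on Cheeger--Tian \cite{ChTi}. Both were localized by Li--Qu--Song--Wu \cite{LQSW}. Estimates of this kind propagate a curvature bound for a short time, which tends to zero as the bound grows. Our main result removes the restriction on time.

We call a Ricci flow \emph{complete} if it is smooth and every time slice is complete. No curvature bound is included in this term.

\begin{theorem}[Curvature estimate]\label{t:main}
For every $T>0$ there exist $\rho(T)$ and $C(T)$ with the following property. Let $(M^4,g(t))$, $-1\le t\le T$, be a complete Ricci flow with $|R|\le1$. If for some $x\in M$ and some $s\in[0,T]$ we have
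\begin{align}
|\Rm|(\cdot,s)\le1\quad\text{on }B_s(x,\rho),
\end{align}
then
\begin{align}
|\Rm|(x,t)\le C\quad\text{for all }t\in[0,T].
\end{align}
\end{theorem}

\begin{remark}
The times $t$ and $s$ may come in either order. For closed manifolds, both the backward estimate and the independence of $C$ from the flow are new.
\end{remark}

\begin{remark}
A curvature bound at one time is needed, as the static flows given by rescaled Eguchi--Hanson metrics show.
\end{remark}

Theorem \ref{t:main} solves the extension problem on complete $4$-manifolds.

\begin{theorem}[Extension]\label{t:extension}
Let $(M^4,g(t))$, $0\le t<T<\infty$, be a complete Ricci flow with $R\le S$.
\begin{enumerate}
\item If the curvature is bounded at one time in $(0,T)$, then it is bounded on $M\times[t_0,T)$ for every $t_0>0$, and the flow extends past $T$ as a complete flow.
\item If the curvature is bounded on compact subintervals of $[0,T)$ and $|\Rm|\le1$ at $t=0$, then $|\Rm|\le C(S,T)$ on $M\times[0,T)$.
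\end{enumerate}
\end{theorem}

Let us describe the proof. We first bound the $L^2$ curvature of a ball at time $t$ \emph{linearly} by the $L^2$ curvature and the volume of a larger ball at time $s$. If this volume is small, $\eps$-regularity finishes the proof. Otherwise the flow is noncollapsed near $x$ with bounded $L^2$ curvature, and curvature can only concentrate in clusters of Ricci-flat bubbles. We show that on short time intervals the size of a cluster changes by at most a fixed factor, uniformly over all such flows. This is too slow for a cluster to form or to dissolve.

\begin{remark}
The plan for the last step is taken from \cite{OA1}. One attaches an ALE end to the cluster and compares the variation of the renormalized Einstein--Hilbert functional with the static inequality of \cite{OA2}. Three devices that we use also appear in \cite{OA1}: a maximal function in time, the Bianchi identity to remove the critical mode on a neck, and a filled end combined with Korn's inequality. The estimates of \cite{OA1} are stated for a fixed closed flow, so we prove here everything that is needed about the flow. We quote without proof the static inequality (Theorem \ref{t:static}) and the estimates of \cite{LQSW} (Theorem \ref{t:LQSW}). Both are from recent preprints.
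\end{remark}

\subsection*{Organization of the paper}
Section \ref{s:pre} collects the quoted results. Section \ref{s:energy} contains the local $L^2$ estimate and settles the collapsed case. Section \ref{s:necks} describes bubbles and necks, and Section \ref{s:ends} constructs the ALE ends. In Section \ref{s:slow} we control the size of a cluster and prove Theorems \ref{t:main} and \ref{t:extension}. Section \ref{s:discussion} lists two remaining questions.

\section{Preliminaries}\label{s:pre}

Unless we rescale, all flows are as in Theorem \ref{t:main}: connected, complete, defined on $[-1,T]$, and with $|R|\le1$. We write $\Box=\partial_t-\Delta$.

\subsection{Complete flows with bounded scalar curvature}
The following are Theorem 1.1, Lemma 4.3, Theorem 1.3, Lemma 2.1, Theorem 1.5 and Theorem 1.6 of \cite{LQSW}.

\begin{theorem}[\cite{LQSW}]\label{t:LQSW}
There are universal constants $C,c,\eps_0>0$ such that the following hold for $0<\tau=t-s\le1$ and $0<r\le1$.
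\begin{enumerate}
\item $d_s-C\sqrt\tau\le d_t\le e^{C\sqrt\tau}d_s+C\sqrt\tau$.
\item $\Vol B_t(y,2r)\le C\,\Vol B_t(y,r)$.
\item The heat kernel satisfies $H(z,t;y,s)\le C\,\Vol B_s(y,\sqrt\tau)^{-1}e^{-cd_s(y,z)^2/\tau}$.
\item If $f$ is bounded and $1$-Lipschitz for $g(s)$, then its heat evolution $u$ satisfies $|\nabla u|\le1$, $|\partial_tu|\le C/\sqrt\tau$ and $|u-f|\le C\sqrt\tau$ at time $t$.
\item If $t\ge-\frac12$, $r<1$ and $|\Rm|\le r^{-2}$ on $B_t(y,r)$ at time $t$, then $|\Rm|\le2r^{-2}$ on $B_t(y,r/2)\times[t-cr^2,t]$.
\item If $t\ge-\frac12$ and $\int_{B_t(y,r)}|\Rm|^2\le\eps_0$, then $|\Rm|\le Cr^{-2}$ on $B_t(y,r/2)$ at time $t$.
\end{enumerate}
\end{theorem}

\subsection{Curvature radius}
Define
\begin{align}
\ell(z,t)=\min\Big\{1,\ \inf_{y}\big(|\Rm|^{-1/2}(y,t)+d_t(z,y)\big)\Big\}.
\end{align}
This function is continuous, is $1$-Lipschitz in $z$, and satisfies $|\Rm|\le\ell^{-2}$. When we rescale a flow, we rescale $\ell$ as a length.

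\begin{lemma}\label{l:radius}
For $s,t\ge-\frac12$ and $k\ge0$ we have
\begin{gather}
|\nabla^k\Rm|\le C_k\ell^{-2-k},\qquad|\nabla^k\Ric|\le C_k\ell^{-1-k},\label{e:crude}\\
\ell(z,t)\le C\big(\ell(z,s)+|t-s|^{1/2}\big).\label{e:holder}
\end{gather}
\end{lemma}

\begin{proof}
Theorem \ref{t:LQSW}(5) bounds the curvature on a backward parabolic ball of radius $c\ell$. On this ball we apply Shi's estimates \cite{Shi} and the improved Ricci estimate of \cite{Wa,BaZh}, in the volume-free form of \cite[Lemma 4.4 and its proof]{GeJi}. This gives \eqref{e:crude}. The same ball gives \eqref{e:holder} for $s<t$.

For the other order we prove $\ell(z,t)\ge\frac12\ell(z,s)-C\sqrt{t-s}$ when $0<t-s\le1$. Let $u$ be the heat evolution of $f=\frac12(\ell(z,s)-d_s(z,\cdot))_+$, and let $v=u-C_1\sqrt{t-s}$ with $C_1$ large. Then $v\le f$, so $v$ is positive only in a compact set. Suppose that $v$ touches $|\Rm|^{-1/2}$ from below for the first time at some point. Since $v$ is $1$-Lipschitz, $\ell=|\Rm|^{-1/2}$ there. From \eqref{e:crude} and
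\begin{align}\label{e:dtRm}
\big|\partial_t|\Rm|\big|\le C\big(|\nabla^2\Ric|+|\Rm||\Ric|\big)
\end{align}
we get $\partial_tv\ge\partial_t|\Rm|^{-1/2}\ge-C$ at that point. For large $C_1$ this contradicts Theorem \ref{t:LQSW}(4). Hence $v\le|\Rm|^{-1/2}$ everywhere, and so $v\le\ell$.
\end{proof}

\subsection{The static inequality on Ricci-flat trees}
Throughout, $\Gamma\subset O(4)$ is a finite group acting freely on $S^3$. Let $g$ be a complete metric with one end, on which $g-\delta=O(r^{-q})$ in coordinates modulo $\Gamma$, with $q>1$. All decay estimates include scaled derivatives. Set
\begin{align}
\cE(g)=\lim_{D\to\infty}\Big(\int_{r<D}R-\int_{r=D}(\partial_jg_{ij}-\partial_ig_{jj})n_i\Big).
\end{align}
This functional scales like length squared. It is unchanged by rotations of the chart and by changes of chart with displacement $O(r^{1-q})$. For variations $h=O(r^{-q})$ we have
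\begin{align}\label{e:variation}
D\cE_g(h)=\int\big\langle\tfrac12Rg-\Ric,h\big\rangle;
\end{align}
see \cite[Lemma 2.1]{OA1}.

A \emph{Ricci-flat tree} is a finite rooted tree of Ricci-flat $4$-manifolds $(V_v,h_v)$. Each $V_v$ consists of a compact core, one exterior end, and one punctured end for each child. Every end has Cartesian coordinates modulo some $\Gamma$. The two groups on an edge are identified and nontrivial. Put $\tau=\log r$ on exterior ends and $\tau=-\log r$ at punctures. We require $h_v-\delta=O(e^{-\mu\tau})$ on joined ends and $h_v-\delta=O(r^{-q})$ on the exterior end of the root, for some $\mu>0$ and $q>1$.

Given lengths $L_e$, truncate both ends of the edge $e$ from $p$ to $c$ at $\tau=L_e$ and glue them by $x_p=e^{-2L_e}x_c$. Put $a_{\rm root}=1$ and $a_c=e^{-2L_e}a_p$. Let $\varrho=a_vr$ on the ends and $\varrho=a_v$ on the cores.

\begin{theorem}[{\cite[Theorem 2.2]{OA2}; see \cite[Section 2]{OA1}}]\label{t:static}
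Fix a Ricci-flat tree. Let $g_i$ be metrics on the glued manifolds, with all $L_e\to\infty$. Assume that $a_v^{-2}g_i\to h_v$ on compact subsets of each $V_v$, and that $a_v^{-2}g_i$ satisfies the above end estimates uniformly, with $20$ scaled derivatives. Assume that $\mathsf M_i\to0$ and that, with $10$ scaled derivatives,
\begin{align}\label{e:statichyp}
\varrho^2|\Ric(g_i)|\le C\mathsf M_i\cdot
\begin{cases}
e^{-\mu\tau}&\text{on joined ends},\\
r^{-q}&\text{on the exterior end of the root},\\
1&\text{on the cores}.
\end{cases}
\end{align}
Then $\cE(g_i)=o(\mathsf M_i)$.
\end{theorem}

\section{Local $L^2$ curvature estimates}\label{s:energy}

In this section we reduce Theorem \ref{t:main} to noncollapsed flows with bounded $L^2$ curvature.

\subsection{A two-sided estimate}

\begin{proposition}\label{p:energy}
There exist $\rho_0(T)\ge1$ and $C(T)$ such that for all $x\in M$, $s\in[0,T]$ and $t\in[-\frac12,T]$,
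\begin{align}
\int_{B_t(x,10)}|\Rm|^2\,dV_t\le C\int_{B_s(x,\rho_0)}\big(|\Rm|^2+1\big)\,dV_s .
\end{align}
\end{proposition}

\begin{remark}
Simon \cite{Si1} bounded the $L^2$ curvature of a closed flow using $|\Ric|^2/(R+C)$ and the Gauss--Bonnet formula. We put the Hessian of the cutoff function into the same quotient, and we move the cutoff at a definite speed.
\end{remark}

\begin{proof}
Let $u$ be the heat evolution of $f=\min\{d_{-1}(x,\cdot),D\}$ from time $-1$, with $D$ large. By Theorem \ref{t:LQSW}(4), for $t\ge-\frac34$ and independently of $D$,
\begin{align}\label{e:u}
|\nabla u|\le1,\qquad|\partial_tu|=|\Delta u|\le C,\qquad|u-f|\le C(1+T).
\end{align}
Put $W=(\Ric,\nabla^2u)$, $Q=3+R-|\nabla u|^2\in[1,4]$ and $Z=|W|^2/Q$. In an evolving orthonormal frame $\Box W=\Rm*W$, and $\Box Q=2|W|^2$. Since $|W|^2/Q$ is a convex function of $(W,Q)$,
\begin{align}\label{e:Z}
\Box Z\le C|\Rm||W|^2-\tfrac18|W|^4 .
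\end{align}
Let $P=|\Rm|^2-4|\Ric|^2+R^2$ be the Gauss--Bonnet integrand. In dimension four the first variation of $P\,dV$ is a double divergence of the variation contracted with the double dual of $\Rm$. Hence, for compactly supported $\varphi$,
\begin{align}\label{e:GB}
\frac d{dt}\int\varphi P=\int P\,\partial_t\varphi+\int\nabla^2\varphi*\Rm*\Ric .
\end{align}

For either sign, and for constants $A,D_\pm$ to be chosen, define
\[
\xi_\pm=(D_\pm-u\mp At)_+,\quad\eta=\frac{\xi_\pm}{1+\xi_\pm},\quad\varphi=\eta^7,\quad\psi=\eta^6,\quad Y_\pm=\int(\varphi P\pm16\psi Z).
\]
Once $A$ and $D_\pm$ are fixed, we take $D$ and then $\rho_0$ so large that all supports lie in $B_{-1}(x,D)\subset B_s(x,\rho_0)$. Their volume is then at most $C(T)V$, where $V=\Vol_sB_s(x,\rho_0)$.

We have $\pm\partial_t\varphi=-7(A\pm\partial_tu)\psi(1-\eta)^2$, as well as $|\nabla^2\varphi|\le C(\psi|W|+\eta^5)$ and $|\partial_t\psi|+|\Delta\psi|\le C_A\eta^4$. For large $A$, \eqref{e:Z} and \eqref{e:GB} give
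\begin{align*}
\pm Y_\pm'&\le\int\Big(-3A\psi(1-\eta)^2|\Rm|^2-2\psi|W|^4+C\psi|\Rm||W|^2+C\eta^5|\Rm||W|+C_A\eta^4|W|^2\Big)\\
&\le\int\big(C\psi-3A\psi(1-\eta)^2\big)|\Rm|^2+C(A,T)V,
\end{align*}
where $C$ does not depend on $A$. Since $\psi\le\frac43\big(\varphi+\psi(1-\eta)^2\big)$, we can fix a universal $A$ such that
\begin{align}\label{e:Y}
\pm Y_\pm'\le C\int\varphi|\Rm|^2+C(T)V .
\end{align}
Note also that $\varphi|\Rm|^2\le\varphi P+16\psi Z$. Testing $\Box Q=2|W|^2$ against $\psi$ gives $\int_{-3/4}^T\int\psi Z\le C(T)V$.

Choose $D_+$ such that $\xi_+\ge1$ on $B_t(x,10)$ for all $t$, and let $D_-=D_++2A+1$. Write $K=\int_{B_s(x,\rho_0)}(|\Rm|^2+1)dV_s$. For the lower sign we have $Y_-(s)\le K$ and
\[
-Y_-'\le CY_-+C\int\psi Z+C(T)V .
\]
Hence $Y_-\le C(T)K$ on $[-\frac34,s]$. Pick $t'\in[-\frac34,-\frac12]$ with $\int\psi Z\le C(T)V$. At time $t'$, the integral of $|\Rm|^2+Z$ over $\{\xi_-\ge1\}$ is at most $C(T)K$. This set contains the support of $\xi_+$, so $Y_+(t')\le C(T)K$. For the upper sign, \eqref{e:Y} gives $Y_+'\le CY_++C(T)V$. Since $Y_+\ge\int\varphi|\Rm|^2$, the proposition follows.
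\end{proof}

\subsection{Volume estimates}

\begin{definition}
A flow with base point $x$ belongs to $\cM(\Lambda)$ if for all $t\in[0,T]$, $r\le1$ and $y\in B_t(x,1)$,
\begin{align}\label{e:class}
\int_{B_t(x,10)}|\Rm|^2\le\Lambda,\qquad\Vol\big(B_t(x,5)\cap\{\ell\le r\}\big)\le\Lambda r^4,\qquad\Lambda^{-1}\le\frac{\Vol B_t(y,r)}{r^4}\le\Lambda .
\end{align}
\end{definition}

\begin{proposition}\label{p:dichotomy}
Let $\rho=2\rho_0$. There exists $\Lambda(T)$ such that, under the assumptions of Theorem \ref{t:main}, either $|\Rm|(x,t)\le\Lambda$ for all $t\in[0,T]$, or the flow belongs to $\cM(\Lambda)$.
\end{proposition}

\begin{proof}
Constants in this proof depend on $T$. Let $V=\Vol_sB_s(x,\rho_0)\le C$. By Proposition \ref{p:energy}, $\int_{B_t(x,10)}|\Rm|^2\le CV$. If $CV\le\eps_0$, the first alternative holds by Theorem \ref{t:LQSW}(6). So assume $V\ge c$.

If $\ell(z,t)\le2r$ and $r$ is small, then $\int_{B_t(z,Cr)}|\Rm|^2>\eps_0$. Therefore
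\begin{align}\label{e:cover}
B_t(x,5)\cap\{\ell\le2r\}\ \text{ is covered by $C$ balls of radius $Cr$}.
\end{align}
By doubling, the part where $\ell\ge r$ is covered by $C$ balls of radius $r/2$ centered in it. Each has volume at most $Cr^4$ by Bishop's inequality. Summing over dyadic scales gives the second estimate in \eqref{e:class}. The upper bound in the third follows, since either $\ell(y,t)\ge2r$ or $B_t(y,r)\subset\{\ell\le3r\}$.

By Theorem \ref{t:LQSW}(1),(2) and $V\ge c$, we have $\Vol B_t(y,r)\ge c(r)>0$ for $y\in B_t(x,4)$. Hence $B_t(x,1)$ contains a point with $\ell\ge c$. Around it there is a backward parabolic ball of definite size, with bounded curvature and definite volume. Perelman's theorem \cite[Theorem 8.2]{Pe} now gives
\[
\Vol B_t(z,r)\ge cr^4\qquad\text{for }z\in B_t(x,2),\ r\le c\ell(z,t).
\]
The proof of that theorem uses a global curvature bound only to ensure that curves of bounded $\mathcal L$-length from a given point stay in a compact set. Here this holds because $R\ge-1$, so that by \eqref{e:u} the function $u$ is bounded along such curves, independently of $D$. Finally, by \eqref{e:cover} every ball $B_t(y,r/2)$ with $y\in B_t(x,1)$ contains a point with $\ell\ge cr$. This gives the lower bound in \eqref{e:class}.
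\end{proof}

\section{Bubbles and necks}\label{s:necks}

From now on all flows belong to $\cM(\Lambda)$, all times lie in $[0,T]$, and constants may depend on $\Lambda$.

\subsection{Blow-up limits}

\begin{lemma}\label{l:limit}
Let $z_i\in B_{t_i}(x_i,\frac12)$ and $r_i\to0$. A subsequence of $(M_i,r_i^{-2}g_i(t_i),z_i)$ converges to a complete Ricci-flat orbifold $X$ with Euclidean volume growth and finitely many singular points. These are exactly the points where $\ell/r_i\to0$, and the convergence is smooth elsewhere.

If $X$ is flat on an open set and $\ell(z_i,t_i)/r_i$ is bounded, then $X=\mathbb R^4/\Gamma$ with $1<|\Gamma|\le C$, and $\ell/r_i$ converges to the distance from the vertex.
\end{lemma}

\begin{proof}
By \eqref{e:class}, \eqref{e:cover} and \eqref{e:crude} there is a Gromov--Hausdorff limit $X$. The set $\Sigma$ where $\ell/r_i\to0$ is finite, and outside $\Sigma$ the convergence is smooth and the limit is Ricci-flat. In the rescaled metrics $|\Ric|\le Cr_i/\ell$, so by \eqref{e:class} we have $\int|\Ric|^3\to0$ on bounded sets.

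We use the comparison estimates of Petersen--Wei \cite{PeWe}. In polar coordinates about any point, let $\omega$ be the volume density and $\psi=(\Delta r-3/r)_+$. Then $\partial_r(\omega/r^3)\le\psi\omega/r^3$ and $\int_{B_D}\psi^6\le C\int_{B_D}|\Ric|^3$. Moreover, for $r<D$,
\begin{align}\label{e:PW}
\big(D^{-4}\Vol B_D\big)^{1/6}-\big(r^{-4}\Vol B_r\big)^{1/6}\le C\Big(D^2\int_{B_D}|\Ric|^3\Big)^{1/6}.
\end{align}
So the Laplacian and volume comparisons hold on $X$.

A tangent space of $X$ at $p\in\Sigma$ is a limit of the same kind. It is smooth and flat away from $p$, because the $L^2$ curvature is bounded. Its volume ratio at $p$ is constant. Hence it is a cone over a finite union of spherical space forms. Suppose the union has two components. In the approximating manifolds, all minimal geodesics from a point in one component to a fixed ball in the other then meet $B(p,\eta)$. The inequality for $\omega$ along these geodesics gives $\Vol B(p,2\eta)\ge c\eta$, which contradicts \eqref{e:class} for small $\eta$. So the link is connected, and $p$ is an orbifold point by the removable singularity theorem \cite{BKN}.

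Suppose the group at $p$ is trivial. Blow up at a minimum point of $\ell$ near $p$, where $\ell=|\Rm|^{-1/2}$. The limit is a complete nonflat Ricci-flat manifold. By \eqref{e:PW} its balls have Euclidean volume, which is impossible.

The last assertion follows from the analyticity of Ricci-flat metrics, since the regular part of $X$ is connected.
\end{proof}

Next we show that a point on a neck keeps its curvature radius as long as the metric around it hardly moves. For $U\subset M$ put
\begin{align}
q_r(s;U)=\sup\Big\{\sum_{k\le2}r^k|\nabla^k\Ric|(w,s):\ w\in U,\ \tfrac r{10}\le\ell(w,s)\le10r\Big\}.
\end{align}

\begin{lemma}\label{l:persist}
There exists $\eps_2>0$ with the following property. Let $z\in B_t(x,\frac14)$, $r=\ell(z,t)\le\eps_2$ and $|t'-t|\le\eps_2$. Assume that $|\Rm|\le\eps_2r^{-2}$ on $B_t(z,r/2)$ at time $t$, and that $|\int_t^{t'}q_r(s;B_t(z,10r))\,ds|\le\eps_2$. Then $|\ell(z,t')-r|\le r/100$.
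\end{lemma}

\begin{proof}
Otherwise take counterexamples with $\eps_2\to0$ and rescale so that $r=1$. By Lemma \ref{l:limit} the slices at time $t$ converge to $\mathbb R^4/\Gamma$ with $\Gamma\ne1$, and $z$ converges to a point of the unit sphere. Take a noncontractible loop in this sphere through $z$, of length at most $\pi$. Let $U$ be its closed $\frac1{10}$-neighborhood, regarded as a subset of $M$.

Moving from $t$ towards $t'$, stop at the first time $t''$ at which $\ell$ has changed by $\frac1{100}$ somewhere on $U$. Up to $t''$ the metric on $U$ changes by $o(1)$ in $C^2$. So the slices at time $t''$ also converge to a flat cone, and $U$ is isometrically immersed in it. The affine holonomy of the loop is a rigid motion with exactly one fixed point. In both cones this point is the developed vertex. Hence the two distances to the vertex agree on $U$, and $\ell$ has changed by $o(1)$. This is a contradiction.
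\end{proof}

\subsection{Coordinates on necks}
We write $|h|_r$ for the $C^{k,1/2}$ norm of a tensor on $A_r=\{r/2\le|x|\le2r\}$, with $j$-th derivatives multiplied by $r^j$. Here $k$ is large and fixed. Lemmas \ref{l:neck}, \ref{l:cap} and \ref{l:stable} each lose a bounded number of derivatives. Since \eqref{e:crude} holds to all orders, we do not record this loss.

Let $d$ be a function on a $4$-manifold. We say that $\{r_1\le d\le r_2\}$ is an \emph{$\eta$-neck} if for each $r\in[r_1,r_2]$ the region $\{r/100\le d\le100r\}$, scaled by $r^{-1}$, is $\eta$-close in $C^k$ to the same annulus in $\mathbb R^4/\Gamma$, with $d/r$ uniformly $\eta$-close to $|x|$. Here $1<|\Gamma|\le C$.

\begin{lemma}\label{l:neck}
There exist $\eta>0$ and $C$ with the following property. Let $\mu\in\{1,\frac32\}$, $r_2\le\infty$, $\eps\le\eta$ and $w(r)=(r_1/r)^\mu+(r/r_2)^\mu$. Assume that on an $\eta$-neck we have $d^2|\Rm|\le\eps$ and $r^2|\Ric|_r\le\eps w(r)$. Then there is a chart modulo $\Gamma$, with $0.9\le|x|/d\le1.1$, such that
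\begin{align}
r^2|\Rm|_r+|g-\delta|_r\le C\eps w(r)\qquad\text{for }8r_1\le r\le r_2/8 .
\end{align}
\end{lemma}

\begin{proof}
For the curvature estimate we may assume $r_2<\infty$. If it fails as $\eta\to0$, consider the point where $d^2|\Rm|/w(d)$ is largest. There $w(d)\to0$. Rescale so that $d=1$ at this point, and divide $\Rm$ by its norm there. By the Bianchi identities, $\Rm$ is a closed $2$-form whose divergence is $O(|\nabla\Ric|)$. Elliptic estimates therefore give in the limit a nonzero closed and coclosed $2$-form on $\mathbb R^4\setminus\{0\}$, bounded by $|x|^{-2}(|x|^\mu+|x|^{-\mu})$.

Its coefficients are harmonic, so it is a sum of closed and coclosed homogeneous terms of degrees $-2$ and $-3$. The first is $|x|^{-2}$ times a constant form, which is not closed unless it vanishes. Inversion carries the second to a closed and coclosed form of degree $-1$, and there is no harmonic function of that degree. This contradiction proves the pointwise estimate. Elliptic regularity gives the derivatives.

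The chart is built scale by scale, as in \cite{BKN}. The cover of an annulus at scale $r$ is simply connected, so patching normal coordinates gives a map to $\mathbb R^4$ which is isometric up to $O(\eps w(r))$. It takes deck transformations to rigid motions up to the same error. Their rotational parts are within this error of a true representation \cite{GKR}, which is conjugate to $\Gamma$. Averaging makes the map equivariant. Consecutive maps differ, up to the same error, by an orthogonal map normalizing $\Gamma$. We rotate the maps successively and glue them with a partition of unity.
\end{proof}

\subsection{The size of a cluster}\label{ss:cluster}
We use constants $\eta\ll\eps_2$ and $\eps_1\ll\eta$. The constant $\eps_1$ is subject to finitely many smallness conditions below, each depending only on $\Lambda$.

\begin{definition}
Let $p\in B_t(x,\frac18)$, $r_0\le\eps_1$ and $\sigma\le\eps_1r_0$. We say that $p$ is a \emph{$(\sigma,r_0)$-cluster} at time $t$ if $\ell(p,t)\le\sigma$ and
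\[
d_t(p,\cdot)^2|\Rm|\le\eps_1/2\quad\text{on }\{\sigma\le d_t(p,\cdot)\le4r_0\}.
\]
\end{definition}

For such a cluster, choose a minimum point $y$ of $\ell$ on $\bar B_t(p,2r_0)$ and put $d=d_t(y,\cdot)$. Then $d(p)\le10\sigma$. We define the \emph{size} of the cluster by
\begin{align}
a(t)=\max\{d(z):\ d(z)\le2r_0,\ d(z)^2|\Rm|(z)\ge\eps_1\}.
\end{align}
Since $|\Rm|(y)=\ell(y)^{-2}$, \eqref{e:crude} gives $c\ell(y)\le a(t)$. Also $a(t)\le100\sigma$. A point $z$ attaining the maximum is called \emph{marked}. It satisfies $a(t)^2|\Rm|(z)=\eps_1$.

If $\eps_1$ is small, then $\{a(t)\le d\le r_0\}$ is an $\eta$-neck, and $|\ell-d|\le\eta r$ on $B_t(y,100r)$ for $a(t)\le r\le r_0$. Indeed, as $\eps_1\to0$, any limit at such a scale is flat on an annulus. By Lemma \ref{l:limit} it is a flat cone, and $y$ converges to its vertex. By \eqref{e:crude} we have $r^2|\Ric|_r\le C\eps_1r/r_0$. So Lemma \ref{l:neck} gives a chart in which
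\begin{align}\label{e:neck}
r^2|\Rm|_r+|g-\delta|_r\le C\eps_1\Big(\frac{a(t)}r+\frac r{r_0}\Big)\qquad\text{for }10a(t)\le r\le r_0/10 .
\end{align}
Here $C$ does not depend on $\eps_1$.

For a cluster at the base point $x$ we also put $\hat a(t)=\max\{a(t),\ell(x,t)\}$.

\begin{lemma}\label{l:compare}
There exist $\eps_3>0$ and $C_0\ge2$ with the following property. Let $x$ be a $(\sigma,r_0)$-cluster at times $t$ and $t'$, with $|t-t'|\le\eps_2$. Assume that $|\int_t^{t'}q_r(s;B_t(x,r_0))\,ds|\le\eps_3$ for all $r\in[a(t)/2,2\hat a(t)]$. Then $a(t')\ge a(t)/C_0$ and $\hat a(t')\ge\hat a(t)/C_0$.
\end{lemma}

\begin{proof}
Let $a=a(t)$ and let $z$ be marked at time $t$. By Lemma \ref{l:persist}, $\ell(z,\cdot)$ stays in $[a/2,2a]$. By \eqref{e:dtRm}, $|\Rm|(z,t')\ge\eps_1/(2a^2)$ if $\eps_3\ll\eps_1$. If $a(t')<a/C_0$ with $C_0$ large, this contradicts \eqref{e:neck} at time $t'$. If $\ell(x,t)>a$, then $x$ lies on the neck, and Lemma \ref{l:persist} gives $\ell(x,t')\ge\ell(x,t)/2$.
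\end{proof}

\section{ALE ends}\label{s:ends}

This section involves no flow. Let $1<|\Gamma|\le C$, and note that $\Gamma$ fixes no nonzero vector. All tensors below are $\Gamma$-equivariant.

\begin{definition}
An \emph{$(\eps,m)$-end} is a metric $g$ on $\{|x|\ge1\}/\Gamma$ with
\[
|g-\delta|_r\le\eps r^{-3/2},\qquad r^2|\Ric|_r\le mr^{-3/2}.
\]
\end{definition}

\subsection{Attaching an end}
Cutting a neck off to the flat metric creates Ricci curvature of size $\eps$. We need an error comparable to the Ricci curvature already present, which is far smaller.

\begin{lemma}\label{l:cap}
Let $\eps$ be small, $L\ge10$ and $mL^2\le\eps$. Let $g=\delta+h$ be a metric on $\{\frac12\le|x|\le4L\}/\Gamma$ such that, for dyadic $r\in[1,2L]$,
\[
|h|_r\le\eps\Big(\frac1r+\frac rL\Big),\qquad|h|_L\le2mL^2,\qquad\sup_r|\Ric|_r+\sum_rr\sup_{A_r}|\partial\Ric|\le m .
\]
Then there is a $(C\eps,Cm)$-end which equals $g$ on $\{1\le|x|\le5\}$.
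\end{lemma}

\begin{proof}
Let $\chi_L$ be a radial cutoff function equal to $1$ on $\{|x|\le L\}$ and to $0$ on $\{|x|\ge2L\}$. Put $\bar g=\delta+\chi_Lh$. For symmetric tensors $s$ vanishing on the unit ball, set
\[
\|s\|=\sup_{r\le L}|s|_r+\sum_{r\le L}r\sup_{A_r}|\partial s|+\sup_{r\ge L}(r/L)^3|s|_r .
\]
Let $u$ be the decaying solution of $\Delta u=s$ on $\mathbb R^4$. Then $|u|\le C\|s\|L^2\min\{1,L/|x|\}$ and $|\partial u(0)|\le C\|s\|L$. Moreover
\[
|u(x)-u(0)-x\cdot\partial u(0)|\le C\|s\||x|^2 .
\]
For the spherical mean of $s$ this follows by integrating an ODE. For the remainder, the suprema over dyadic annuli have sum at most $C\|s\|$, and each annulus contributes at most $C|x|^2$ times its supremum.

Write $\delta^*$ for the symmetrized gradient. Let $p$ be the polynomial vector field of degree at most two with $\delta^*p=u(0)+x\cdot\partial u(0)$, $p(0)=0$ and $\partial p(0)$ symmetric. The constant vector $\Delta p$ is $\Gamma$-invariant, so it vanishes. Put
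\[
\kappa=u-\delta^*(\chi_Lp),\qquad X=\operatorname{div}\kappa-\tfrac12d\operatorname{tr}\kappa+\tfrac12\Delta(\chi_Lp).
\]
By the Schauder estimates,
\begin{align}\label{e:kappa}
|\kappa|_r+r|X|_r\le C\|s\|\min\{r^2,L^3/r\}.
\end{align}
The linearization of $\Ric$ at $\delta$ takes $\kappa$ to $-\frac12s+\delta^*X$. Thus $\hat g=\bar g+\kappa$ satisfies
\[
\Ric(\hat g)-\delta^*_{\hat g}X=\Ric(\bar g)-\tfrac12s+\mathcal Q(s).
\]
Here $\mathcal Q(0)=0$, and for $\|s\|,\|s'\|\le Cm$,
\[
|\mathcal Q(s)-\mathcal Q(s')|_r\le C\Big(|\chi_Lh|_r+m\min\{r^2,L^3/r\}\Big)\min\{1,L^3/r^3\}\,\|s-s'\| .
\]
The dyadic sum of the first factor is at most $C\eps$. Let $\zeta$ be a cutoff function equal to $0$ for $|x|\le1$ and to $1$ for $|x|\ge2$. Our assumptions give $\|\zeta\Ric(\bar g)\|\le Cm$. So the map $s\mapsto2\zeta(\Ric(\bar g)+\mathcal Q(s))$ is a contraction with a fixed point of norm at most $Cm$. For this $s$ we have $\Ric(\hat g)=\delta^*_{\hat g}X$ on $\{|x|\ge2\}$.

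On this region the Bianchi identity gives $\Delta_{\hat g}X+\Ric_{\hat g}(X)=0$. At every scale this is a $C\eps$-perturbation of the flat Laplace equation. Equivariant vector fields have zero mean on each sphere. On such fields the flat Laplacian is invertible in the weighted H\"older spaces with decay $r^{-\nu}$, for $0<\nu<3$. Cut $X$ off in $\{2\le|x|\le3\}$, where it is $O(m)$. Existence for $\nu=\frac52$ and uniqueness for $\nu=1$ give $|X|_r\le Cmr^{-5/2}$. Hence $r^2|\Ric(\hat g)|_r\le Cmr^{-3/2}$.

Interpolate between $g$ and $\hat g$ on $\{5\le|x|\le6\}$. By \eqref{e:kappa} this preserves the Ricci bound. Lemma \ref{l:neck} with $\mu=\frac32$ and $r_2=\infty$ gives a chart at infinity with error $C\eps r^{-3/2}$. On a fixed annulus it is $C\eps$-close to the old chart after a rotation, so the two charts can be joined there.
\end{proof}

\subsection{Dependence on the end}

\begin{lemma}\label{l:stable}
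Let $\eps$ be small and $m\le\eps$. Let $g_1,g_2$ be complete metrics, each consisting of a compact part and an $(\eps,m)$-end. If they agree on the compact part and on $\{1\le|x|\le2\}$, then $|\cE(g_1)-\cE(g_2)|\le Cm^2$.
\end{lemma}

\begin{proof}
Lift the ends and cut them off to $\delta$ inside $\{|x|\le\frac32\}$. This gives metrics $\bar g_1,\bar g_2$ on $\mathbb R^4$ which agree on the ball $B_2$. Each has equivariant harmonic coordinates $F_\alpha=x+O(\eps r^{-1/2})$. After a rotation which commutes with $\Gamma$ and is $C\eps$-close to the identity, $dF_\alpha(0)$ is symmetric. The tensors $H_\alpha=(F_\alpha)_*\bar g_\alpha-\delta$ satisfy
\[
(\delta+H_\alpha)^{ij}\partial_i\partial_jH_\alpha+O(|\partial H_\alpha|^2)=-2(F_\alpha)_*\Ric(\bar g_\alpha).
\]
Now $\Ric(\bar g_\alpha)$ is the sum of a common tensor of size $C\eps$ supported in $B_2$ and a term $O(mr^{-7/2})$. Put $\xi=F_1-F_2$, and let $\|\cdot\|$ be the $C^{k,1/2}$ norm with decay $r^{-3/2}$. Subtracting the equations gives
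\[
\|H_1-H_2\|\le Cm+C\eps\|\xi\|_{C^{k,1/2}(B_2)} .
\]
On $B_2$ we have $F_1^*(\delta+H_1)=F_2^*(\delta+H_2)$. Therefore
\[
\|\delta^*\xi\|_{C^{k-1,1/2}(B_2)}\le C\|H_1-H_2\|+C\eps\|\xi\|_{C^{k,1/2}(B_2)} .
\]
The second derivatives of $\xi$ are combinations of first derivatives of $\delta^*\xi$. Also $\xi(0)=0$ and $d\xi(0)$ is symmetric. So the left side controls $\|\xi\|_{C^{k,1/2}(B_2)}$, and both $\xi|_{B_2}$ and $\|H_1-H_2\|$ are $O(m)$.

Modify $\Phi=F_2^{-1}\circ F_1$ inside $B_2$ so that it is the identity on $B_{3/2}$. Then $\Phi^*g_2-g_1$ is supported in the end and is $O(mr^{-3/2})$. Moreover $\cE(\Phi^*g_2)=\cE(g_2)$. Along the segment from $g_1$ to $\Phi^*g_2$, the Ricci curvature of the end is $O(mr^{-7/2})$. The lemma now follows from \eqref{e:variation}.
\end{proof}

\section{Slow variation of clusters}\label{s:slow}

The main result of this section is the following. The constant $C_0$ in it does not depend on $\theta$.

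\begin{proposition}\label{p:slow}
Fix $r_0\le\eps_1$ and $\theta>0$. Consider flows in $\cM(\Lambda)$ and intervals $J_i$ with $|J_i|\to0$. Assume that $x_i$ is a $(\sigma_i,r_0)$-cluster at all times in $J_i$, where $\sigma_i\to0$. Then for large $i$,
\[
\hat a(t')\ge\hat a(t)/C_0
\]
whenever $t,t'\in J_i$ have distance at least $\theta|J_i|$ from $\partial J_i$.
\end{proposition}

We will multiply lengths by factors $\lambda_i\to\infty$ and translate time, so that a part of $J_i$ becomes a fixed bounded open interval $I$. Then
\begin{align}\label{e:crude2}
|R|\le\lambda_i^{-2},\qquad|\nabla^k\Ric|\le C_k\lambda_i^{-1}\ell^{-1-k},
\end{align}
and the neck \eqref{e:neck} extends to the radius $\lambda_ir_0/10\to\infty$. Level sets of $\ell$, and the supremum defining $q_r(t)$, are taken inside $B_t(x_i,2\lambda_ir_0)$. By \eqref{e:crude2} and Lemma \ref{l:persist}, on a neck $\ell$ changes by at most one percent over times $O(\ell)$.

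We fix a large constant $N_0=N_0(\Lambda)$. The key step is the following self-improvement.

\begin{proposition}\label{p:core}
Assume that, after this rescaling, there are numbers $a_i$ with $a(t)\le a_i$ and $a_i/a(t)$ uniformly bounded on $I$, and that
\begin{align}\label{e:apriori}
\int_I\int_{\ell\le16N_0a_i}|\Ric|^2=O(a_i^4).
\end{align}
Then for every interval $I'\Subset I$ and every $N$,
\begin{align}\label{e:core}
\int_{I'}\int_{\ell\le Na_i}|\Ric|^2=o(a_i^4),\qquad\sup_{r\ge a_i/N}\int_{I'}q_r\,dt\to0 .
\end{align}
\end{proposition}

If $a_i$ is bounded below, this follows from \eqref{e:crude2} and \eqref{e:class}. In the next three subsections we therefore assume $a_i\to0$. We write $b=Na_i$, where $N\ge N_0$ is fixed as $i\to\infty$.

\subsection{Ricci curvature on the outer neck}
Let $I''\Subset I'\Subset I$, and let $c_*>0$ be small depending on these intervals. Put
\[
\beta=b^{-2}\Big(\int_{I'}\int_{b/16\le\ell\le16b}|\Ric|^2\Big)^{1/2}.
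\]
With $r$ running over the numbers $2^jb$ in $[b/4,c_*]$, put
\[
e(t)=\sup_{|s-t|\le b^2}\Big(\sup_{b/4\le\ell\le8b}|\Ric|+\sum_r\ \sup_{r\le\ell\le2r}\ \sum_{j=1}^{k+1}r^j|\nabla^j\Ric|\Big)(s).
\]

\begin{lemma}\label{l:outer}
There is a constant $C$, independent of $N$ and of the intervals, such that
\begin{gather}
r^{-2}\Big(\int_{I''}\int_{r\le\ell\le2r}|\Ric|^2\Big)^{1/2}\le C\beta\,\frac{b^2}{r^2}+o(1)\quad\text{uniformly for }b\le r\le c_*,\label{e:decay}\\
\|e\|_{L^2(I'')}\le C\beta+o(1).\label{e:eL2}
\end{gather}
\end{lemma}

\begin{proof}
For a function $F$ on space-time let $\|F\|_r=r^{-2}\|F\|_{L^2(\{r\le\ell\le2r\})}$, and let $HF$ be its heat potential. Let $r=\ell(z,t)$, $r'=\ell(y,s)$ and $\tau=t-s$. By Theorem \ref{t:LQSW}(3) and \eqref{e:class}, $H(z,t;y,s)\le C\tau^{-2}$. If $r/r'$ or $r'/r$ is large, then \eqref{e:holder} improves this to $C(\max\{r,r'\}^2+\tau)^{-2}$. The integral of $H$ in either space variable is bounded, and $\Vol\{\ell\le r\}\le\Lambda r^4$. Schur's test gives
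\begin{align}\label{e:schur}
\|HF\|_r\le C\sum_{r'}r'^2\min\{1,r'^2/r^2\}\|F\|_{r'} .
\end{align}

By smoothing $\ell$ at its own parabolic scale, construct a cutoff function supported in $\{b/12\le\ell\le8c_*\}$ and equal to $1$ on $\{b/6\le\ell\le4c_*\}$. Multiply it by a function of time which is supported in $I'$ and equals $1$ near $\overline{I''}$. Call the product $\chi$, and put $u=\chi|\Ric|$ and $v=\chi|\nabla\Ric|$.

Let $w(r)=\eps_1(a_i/r+r/(\lambda_ir_0))$. Its dyadic sum is at most $C\eps_1$. The evolution equations of $\Ric$ and $\nabla\Ric$, together with \eqref{e:neck}, give
\[
\Box u\le Cw(\ell)\ell^{-2}u+F_0,\qquad\Box v\le Cw(\ell)\ell^{-2}v+Cw(\ell)\ell^{-3}u+F_1,
\]
where $F_0$ and $F_1$ contain the derivatives of $\chi$. We bound these by interior parabolic estimates at the inner cutoff, and by \eqref{e:crude2} at the outer and time cutoffs. This gives
\[
r^2\|F_0\|_r+r^3\|F_1\|_r\le C\beta\,\mathbf 1_{\{b/16\le r\le b\}}+o(1)\,r .
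\]
Apply Duhamel's formula and \eqref{e:schur} to $u$, with the weight $\beta b^2/r^2+o(1)$. The potential term is absorbed because $\eps_1$ is small, and we obtain \eqref{e:decay}. For $v$, multiply \eqref{e:schur} by $r$ and sum over $r$:
\[
\sum_rr\|v\|_r\le C\sum_r\Big(w(r)\big(r\|v\|_r+\|u\|_r\big)+r^3\|F_1\|_r\Big).
\]
Hence $\sum_rr\|v\|_r\le C\beta+o(1)$.

By interior estimates, the $r$-th term in $e(t)$ is bounded by the $L^2$ average of $rv+w(r)u$ over $\{\ell\sim r\}$ and a time window of length $Cr^2$. The first term is bounded in the same way by $u$. Minkowski's inequality now gives \eqref{e:eL2}.
\end{proof}

Applying \eqref{e:decay} with $N=N_0$ and using \eqref{e:apriori}, we find for every $I'\Subset I$ that
\begin{align}\label{e:annuli}
\sup_{N\ge N_0}\ \limsup_{i\to\infty}\ a_i^{-4}\int_{I'}\int_{b/16\le\ell\le16b}|\Ric|^2<\infty .
\end{align}
In particular $\beta$ is bounded for each fixed $N$.

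We now attach an end at each time $t\in I''$. By \eqref{e:neck} there are $\gamma_i\to0$ such that $|g-\delta|_r\le\gamma_ir^2$ at $r=c_*/8$. Integrating $\nabla\Ric$ radially shows that $|\Ric|\le Ce(t)$ on $\{b/4\le\ell\le c_*\}$. Use $b$ as the unit of length in the chart \eqref{e:neck}, and put
\[
\eps=C\eps_1,\qquad m(t)=Cb^2\big(e(t)+\gamma_i\big),\qquad L=\min\Big\{\frac{c_*}{8b},\sqrt{\frac\eps{m(t)}}\Big\}.
\]
By \eqref{e:crude2}, $m(t)\to0$ uniformly, so $L\ge10$. The assumptions of Lemma \ref{l:cap} hold for either value of $L$. We obtain a complete metric $\tilde g(t)$ which equals $g(t)$ on the cluster and out to $|x|=5b$. In units of $b$ it has a $(C\eps,Cm(t))$-end.

\subsection{The functional at good times}

\begin{lemma}\label{l:good}
Let $t_i\in I''$ be times with $e(t_i)=O(1)$ and
\begin{align}\label{e:maximal}
\sup_{0<\tau<c_*}\frac1\tau\int_{t_i-\tau}^{t_i}\int_{\ell\le16b}|\Ric|^2=O(a_i^4).
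\end{align}
Then $\cE(\tilde g(t_i))=o(a_i^4)$.
\end{lemma}

\begin{proof}
We check the assumptions of Theorem \ref{t:static}, along a subsequence of any given subsequence, for $a_i^{-2}\tilde g(t_i)$ with $\mathsf M_i=a_i^2$. Constants in the final bounds may depend on $N$ and on the sequence.

\emph{The tree.} By Lemma \ref{l:limit} and the end estimates, $a_i^{-2}\tilde g(t_i)$ converges to a nonflat Ricci-flat orbifold with decay rate $q=\frac32$. Its regular part is the root.

Suppose that a vertex with scale $a_p$ has a singular point. Then the approximating points are $(o(a_p),ca_p)$-clusters for some small $c>0$. Let $a_c$ be their size, and take the limit at scale $a_c$ as a child. By \eqref{e:neck}, the region between the two vertices has a chart with error $C\eps_1(\varrho_1/\varrho+\varrho/\varrho_2)$ on $\{\varrho_1\le\varrho\le\varrho_2\}$. Here $\varrho=|x|$, $\varrho_1=20a_c$ and $\varrho_2=ca_p/20$.

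Each vertex carries a definite amount of $L^2$ curvature near its marked point, and these regions are disjoint. So the process ends with a finite tree. The neck charts converge to charts on the ends of the vertices, and their groups are nontrivial. This gives all the assumptions on the metrics.

On the cores, \eqref{e:statichyp} follows from \eqref{e:maximal} and interior estimates for $\Box\Ric=\Rm*\Ric$. On the end of the root it follows from $m(t_i)=O(a_i^2)$. It remains to find $\mu>0$ such that on each inner neck, with derivatives,
\begin{align}\label{e:inner}
\varrho_0^2|\Ric|\le Ca_i^2\big((\varrho_1/\varrho_0)^\mu+(\varrho_0/\varrho_2)^\mu\big)\quad\text{at }\varrho=\varrho_0\in[8\varrho_1,\varrho_2/8].
\end{align}

\emph{The inner necks.} Write $\tau=t_i-t$. By \eqref{e:crude2} and Lemma \ref{l:persist}, the metric stays $C\eps_1$-close to $\delta$, in the chart of time $t_i$, on
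\[
\Omega=\{\max\{\varrho_1,\tau\}\le\varrho\le\varrho_2,\ 0\le\tau\le\varrho_2^2\}.
\]
Choose $\chi$ supported in $\Omega$, with $\varrho|\nabla\chi|+\varrho^2|\partial_t\chi|\le C$, and equal to $1$ where $2\max\{\varrho_1,\tau\}\le\varrho\le\varrho_2/2$ and $\tau\le\varrho_2^2/2$. Let $\Omega'$ be the rest of $\Omega$. Put
\[
G=\Ric-\tfrac12Rg,\qquad\psi=\varrho^{1+\mu}(\varrho_0^2+\varrho^2+\mu\tau)^{-3/4},\qquad U=\chi\psi G .
\]
Then $\varrho\partial_\varrho\psi/\psi\in[-\frac12,1+\mu]$ and $\varrho^2|\partial_t\psi|/\psi\le\mu$. Also $|G|=|\Ric|$ and $\Box G=\Rm*G$. Let $\mathcal B=\iint_{\Omega'}\varrho^{-2}\psi^2|G|^2$. Testing the equation against $\chi^2\psi^2G$ gives
\begin{align}\label{e:cacc}
\iint|\partial U|^2\le(1+C\mu+C\eps_1)\iint\frac{|U|^2}{\varrho^2}+C_\mu\mathcal B .
\end{align}

On the other hand, for $V=\varrho U$ we have on $\mathbb R^4$ the identity
\[
\int|\partial U|^2=\int\frac{|U|^2}{\varrho^2}+\int\frac{|\partial V|^2}{\varrho^2}.
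\]
Since $\operatorname{div}G=0$ and $\varrho\,\partial_\varrho\log(\varrho\psi)\ge\frac12$, we have
\[
|V(\partial_\varrho,\cdot)|\le C\varrho|\partial V|+C\eps_1|V|+C\varrho\psi|G|\mathbf 1_{\Omega'} .
\]
For matrix-valued functions on $S^3$, the Poincar\'e inequality gives $\int|V|^2\le C\int(|\nabla V|^2+|V(x,\cdot)|^2)$. Combining these three facts, we get a universal $c_1>0$ with
\[
\iint|\partial U|^2\ge(1+c_1)\iint\frac{|U|^2}{\varrho^2}-C\mathcal B .
\]
For small $\mu$ and $\eps_1$, comparison with \eqref{e:cacc} yields $\iint\varrho^{-2}|U|^2\le C\mathcal B$.

Multiply this by $\varrho_0^{3-2\mu}$. The weight $\varrho^{-2}\psi^2$ becomes
\[
(\varrho/\varrho_0)^{2\mu}\big(1+(\varrho^2+\mu\tau)/\varrho_0^2\big)^{-3/2},
\]
which is comparable to $1$ on a parabolic ball of radius $c\varrho_0$ at $(\varrho_0,t_i)$. We estimate the integral over $\Omega'$ by \eqref{e:maximal}, on dyadic intervals of $\tau$. The part where $\varrho\le2\max\{\varrho_1,\tau\}$ contributes at most $Ca_i^4\varrho_0^2\big((\varrho_1/\varrho_0)^{2\mu}+\varrho_0^{2\mu}\big)$. The rest contributes at most $Ca_i^4\varrho_0^2(\varrho_0/\varrho_2)^{1-2\mu}$. Since $\varrho_2\le1$, interior estimates give \eqref{e:inner}.

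Theorem \ref{t:static} now gives $a_i^{-2}\cE(\tilde g(t_i))=o(a_i^2)$.
\end{proof}

\subsection{Proving Proposition \ref{p:core}}
We first compare two times $t<t'\le t+b^2$ in $I''$. In the chart of time $t$, let $\zeta$ be a cutoff function equal to $1$ inside $|x|=4b$ and to $0$ outside $|x|=5b$. Consider the path
\[
g_s=\tilde g(t)+\zeta\big(g(s)-g(t)\big),\qquad t\le s\le t' .
\]
Where $\zeta=1$ this is the Ricci flow, and the integrand in \eqref{e:variation} is $2|\Ric|^2-R^2$. Where $0<\zeta<1$, both the Ricci curvature and the velocity of $g_s$ are $O(m(t))$ in units of $b$.

The metrics $g_{t'}$ and $\tilde g(t')$ both equal $g(t')$ inside $|x|=3b$. On $\{b\le|x|\le3b\}$ their charts are equivariant and almost isometric, so they are $C\eps$-close after a rotation. We may therefore assume that the charts agree for $|x|\le2b$, and Lemma \ref{l:stable} applies. Altogether,
\begin{align}\label{e:step}
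\cE(\tilde g(t'))-\cE(\tilde g(t))\ge\int_t^{t'}\!\!\int_{\ell\le b}|\Ric|^2-C\lambda_i^{-4}b^6-Cb^2\big(m(t)^2+m(t')^2\big).
\end{align}

Let $I'''\Subset I''$. By \eqref{e:apriori}, \eqref{e:annuli}, \eqref{e:eL2} and the Hardy--Littlewood maximal inequality, there are times in $I''$ on both sides of $I'''$ to which Lemma \ref{l:good} applies. Divide the interval between them at points $t_j$ into steps of length between $b^2/2$ and $b^2$. Since $e$ is a supremum over windows of length $2b^2$, we have $\sum_jb^2e(t_j)^2\le C\|e\|^2_{L^2(I'')}$. Summing \eqref{e:step} and using \eqref{e:eL2}, we obtain
\begin{align}\label{e:hole}
\int_{I'''}\int_{\ell\le b}|\Ric|^2\le C\int_{I'}\int_{b/16\le\ell\le16b}|\Ric|^2+o(a_i^4).
\end{align}
This holds for all $I'''\Subset I'\Subset I$, with $C$ independent of $N$.

We use \eqref{e:hole} twice. Together with \eqref{e:annuli}, it shows that for each $I'\Subset I$ the quantity $\limsup_ia_i^{-4}\int_{I'}\int_{\ell\le Na_i}|\Ric|^2$ is bounded independently of $N$. Pass to a subsequence along which $a_i^{-4}\int_{I'}\int_{b/16\le\ell\le16b}|\Ric|^2$ converges for every dyadic $N$. These limits are then summable in $N$, so they tend to zero. A second application of \eqref{e:hole}, with $N\to\infty$, gives the first statement in \eqref{e:core}.

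For the second statement let $r_i\ge a_i/N$. If $r_i$ is bounded below, use \eqref{e:crude2}. If $r_i\to0$, interior estimates bound $\int_{I'}q_{r_i}$ by $Cr_i^{-2}$ times the space-time $L^2$ norm of $\Ric$ on $\{\ell\sim r_i\}$. This tends to zero by the first statement when $r_i/a_i$ is bounded, and by \eqref{e:decay} when $r_i/a_i\to\infty$. \qed

\subsection{Proving Proposition \ref{p:slow}}
We remove the assumptions of Proposition \ref{p:core} by point picking in time. For $t\in J_i$, let $\tau(t)$ be the supremum of all $\tau\le{\rm dist}(t,\partial J_i)$ such that
\[
\frac1{2C_0}\le\frac{a(t')}{a(t)}\le2C_0\ \text{ for }|t'-t|<\tau,\qquad\tau\int_{t-\tau}^{t+\tau}\int_{\ell\le32C_0N_0a(t)}|\Ric|^2\le a(t)^4 .
\]
Both conditions are scale invariant. Let $J_i'$ be the closed interval obtained by removing $\theta|J_i|/2$ from each end of $J_i$, and let
\[
\nu_i=\inf_{J_i'}\frac{\tau(t)}{{\rm dist}(t,\partial J_i')}.
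\]
For each fixed $i$, the size $a(t)$ is bounded below on $J_i$. So $\nu_i>0$ by \eqref{e:crude} and Lemma \ref{l:compare}.

We claim that $\nu_i>\frac1{20}$ for large $i$. Otherwise choose $t_i$ at which the quotient is at most $2\nu_i\le\frac1{10}$. Rescale and translate so that $t_i=0$ and $\tau(t_i)=1$. Then $\tau(t)\ge\frac13$ for $|t|\le3$. Hence Proposition \ref{p:core} applies on each interval $(t-\frac13,t+\frac13)$, with $a_i=2C_0a(t)$. Finitely many of these intervals cover $[-2,2]$, so \eqref{e:core} holds on $[-2,2]$ with $a_i=a(0)$. By Lemma \ref{l:compare}, $a(t')/a(t)\ge1/C_0$ for all $t,t'\in[-2,2]$ when $i$ is large. Together with the first statement in \eqref{e:core}, this gives $\tau(t_i)\ge2$, a contradiction.

Now rescale $J_i$ to unit length. By the claim, $\tau(t)\ge\theta/40$ at all times with distance at least $\theta$ from $\partial J_i$. The same covering argument gives \eqref{e:core} on this set of times, and Lemma \ref{l:compare} completes the proof. \qed

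\subsection{Proving Theorem \ref{t:main}}
Take $\rho=2\rho_0$ and suppose that the theorem fails. By Proposition \ref{p:dichotomy} there are flows in $\cM(\Lambda)$ and times $s_i,t_i\in[0,T]$ with $\ell(x_i,s_i)=1$ and $\ell(x_i,t_i)\to0$.

Pass to a subsequence such that $s_i$ and $t_i$ converge and $\ell(x_i,t)$ converges for all rational $t$. By \eqref{e:holder}, at each time either $\ell(x_i,t)\to0$ or $\liminf\ell(x_i,t)>0$. The times of the first kind form a closed, nonempty, proper subset of $[0,T]$. So there are a time $t_*$ and a sign such that
\begin{align}\label{e:tstar}
\ell(x_i,t_*)\to0,\qquad\liminf_{i\to\infty}\ell(x_i,t_*\pm u)>0\quad\text{for all small }u>0 .
\end{align}

Push the measures $|\Rm|^2dV$ at time $t_*$ forward to $[0,1]$ by the distance from $x_i$, and pass to a weak limit. Choose $r_0\le\eps_1$ such that the limit gives very small mass to $(0,10r_0]$. By Theorem \ref{t:LQSW}(6), \eqref{e:crude} and \eqref{e:class}, for every $\sigma>0$ and all large $i$,
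\[
d_{t_*}(x_i,\cdot)^2|\Rm|\le\eps_1/8\quad\text{on }\{\sigma/2\le d_{t_*}(x_i,\cdot)\le5r_0\}.
\]
Take $\sigma=C_1\sqrt u$, with $C_1$ large and $u$ small. For $|t-t_*|\le2u$, the radius $\ell$ on this region stays above a fixed multiple of the distance, by \eqref{e:holder}. By \eqref{e:crude} and \eqref{e:dtRm}, the left side above then changes by $O(\sqrt u)$. Distances are controlled by Theorem \ref{t:LQSW}(1), and $\ell(x_i,t)\le\sigma$ by \eqref{e:holder}. Hence, for small $u$ and $i\ge i(u)$, the point $x_i$ is a $(C_1\sqrt u,r_0)$-cluster at all times with $|t-t_*|\le2u$. In particular
\begin{align}\label{e:upper}
\hat a(t_*\pm u)\le100C_1\sqrt u .
\end{align}

Let $\vartheta=(2C_0)^{-2}$. For every sufficiently small $u$ and all large $i$, depending on $u$, we have
\begin{align}\label{e:iterate}
\hat a(t_*\pm\vartheta u)\ge\hat a(t_*\pm u)/C_0 .
\end{align}
Indeed, otherwise a diagonal sequence with $u\to0$ contradicts Proposition \ref{p:slow}, applied to the intervals between $t_*$ and $t_*\pm2u$ with $\theta=\vartheta/2$.

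Iterate \eqref{e:iterate} $j$ times and use \eqref{e:upper}. This gives
\[
\liminf_{i\to\infty}\ell(x_i,t_*\pm u)\le C_0^j\cdot100C_1\sqrt{\vartheta^ju}=100C_1\,2^{-j}\sqrt u .
\]
Letting $j\to\infty$ contradicts \eqref{e:tstar}. \qed

\subsection{Proving Theorem \ref{t:extension}}
(1) Let the curvature be bounded at time $s\in(0,T)$, and let $0<t_0\le s$. By \cite{Chen} we have $R\ge-2/t$, so $|R|$ is bounded on $[t_0/2,T)$. Translate $t_0$ to $0$ and rescale, so that the flow is defined on $[-1,T_1)$, $|R|\le1$, and $|\Rm|\le1$ at the time corresponding to $s$.

For $T'<T_1$ close to $T_1$, a further parabolic dilation by $T_1/T'\in(1,2]$ preserves these assumptions and takes $[0,T']$ to $[0,T_1]$. Theorem \ref{t:main} gives $|\Rm|\le2C(T_1)$ on $M\times[0,T']$, independently of $T'$. So the flow converges smoothly to a complete metric of bounded curvature, and it continues by Shi's theorem \cite{Shi}.

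(2) By the maximum principle, $|\Rm|\le2$ up to a universal time $t_0$, and $R\ge-C$ at all times. If $T>t_0$, apply the argument of (1) with $s=t_0$. The rescaling factor then depends only on $S$. \qed

\section{Further discussions}\label{s:discussion}

The constants $\rho(T)$ and $\Lambda(T)$ are effective. The constant $C(T)$ in Theorem \ref{t:main} is not, because Theorem \ref{t:static} is a statement about sequences. We do not know how fast $C(T)$ must grow.

The curvature assumption in Theorem \ref{t:main} is local, while completeness and the scalar curvature bound are assumed on all of $M$. They enter through Theorem \ref{t:LQSW} and Perelman's noncollapsing theorem. We do not prove a version for incomplete flows.

\end{document}
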